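\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\dtv}{\mathsf{d}_{\mathsf{TV}}}
\newcommand{\eo}{\mathrm{eo}}
\newcommand{\bc}{\mathrm{bc}}

\title{Finite and infinite de Finetti theorems for\\ graphs and binary matrices with arbitrary degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A uniformly random graph with given degrees, or binary matrix with given margins, is often approximated by the maximum entropy model, which has independent entries. Barvinok asked whether this approximation is accurate for individual entries. Earlier answers constrain the whole degree sequence. In this paper, we prove a bound for every degree sequence on $n$ vertices: a fixed set of edges $ij$ is asymptotically distributed as in the independent model whenever $V_iV_j/n\to\infty$ for those edges, where $V_i$ is the variance of the degree of $i$ in that model. As a condition on $V_iV_j/n$, this is best possible. Along the way, we count the graphs with any given degrees up to a factor $e^{O(n)}$. We also treat the infinite version of the problem, which goes back to Lauritzen, and determine exactly which Rasch models and $\beta$-models obey a zero-one law and which distributions are mixtures of these. The proofs adapt the weighted swaps of Barber, Cand\`es, Ramdas, and Tibshirani.
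\end{abstract}

\section{Introduction}\label{sec:intro}

If a long run of coin tosses is conditioned on its number of heads, then any few of the tosses remain nearly independent. This is the finite form of de Finetti's theorem \citep{df80}. The infinite form says that a binary sequence whose initial segments are uniform given their sums is a mixture of coin-tossing processes.

Both statements condition on a single number. For graphs, the natural counterpart is to condition on all of the degrees, so that the number of constraints grows with the system. The role of coin tossing is then played by the \emph{$\beta$-model}, in which edges appear independently with probabilities
\begin{equation}\label{eq:beta}
z_{ij}=\frac{\alpha_i\alpha_j}{1+\alpha_i\alpha_j},\qquad \alpha_i\in(0,\infty).
\end{equation}
For bipartite graphs, that is, for binary matrices, this is the model of \citet{rasch60}.

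When \eqref{eq:beta} is fitted to given degrees, it is called the maximum entropy model. \citet{barvinok10} proved that this model predicts the sum of a uniformly random binary matrix over any sufficiently large set of entries, and he asked whether it also predicts individual entries. In its general form, the question is:
\begin{itemize}
\item[Q1.] For an arbitrary degree sequence, when are given edges of the uniform random graph distributed as in the maximum entropy model?
\end{itemize}
The infinite version was studied by \citet{lauritzen88}, and it leads to two more questions:
\begin{itemize}
\item[Q2.] Which infinite models \eqref{eq:beta} obey a zero-one law for the events that are invariant under degree-preserving changes?
\item[Q3.] Which infinite random graphs are mixtures of these models?
\end{itemize}
Our main result, Theorem~\ref{thm:main}, answers Q1 with a bound that involves only $n$ and the endpoints of the given edges. Proposition~\ref{prop:sharp} shows that the resulting threshold cannot be lowered. Theorems~\ref{thm:01} and~\ref{thm:dF} answer Q2 and Q3 by conditions that are necessary and sufficient.

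\paragraph{General assumptions and notation.}
Graphs are simple and labeled. We identify a graph with its edge indicators $x_e$, where $e=ij$ runs over unordered pairs of distinct vertices. Throughout, $d=(d_1,\dots,d_n)$ is the degree sequence of at least one graph on $[n]$, and $N(d)$ is the number of such graphs. In the finite setting, $X$ is uniformly distributed over them. We write $\dtv$ for total variation distance, and $h(t)=-t\log t-(1-t)\log(1-t)$. The letters $c,C$ denote positive \emph{absolute} constants, which may change from line to line.

\section{Fixed degrees and independent edges}

The parameters in \eqref{eq:beta} cannot always be fitted exactly, for instance when the degrees force some edges to be present. The following definition covers all cases.

\begin{definition}[Maximum entropy model]\label{def:Z}
Let $\Pcal(d)$ be the set of vectors $(x_e)$ with entries in $[0,1]$ and $\sum_{j\ne i}x_{ij}=d_i$ for all $i$. Let $Z=(z_e)$ be the unique maximizer of $H(x)=\sum_eh(x_e)$ over $\Pcal(d)$. The \emph{maximum entropy model} $P_Z$ includes each edge $e$ independently with probability $z_e$.
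\end{definition}

If all $z_e$ lie in $(0,1)$, then $Z$ has the form \eqref{eq:beta}.

In the infinite setting, let $K$ be either the complete graph on $\mathbb{N}$, which has one \emph{side}, or the complete bipartite graph on two copies of $\mathbb{N}$, which has two sides. Let $K_n$ be the subgraph spanned by the first $n$ vertices of each side.

\begin{definition}[Summarized distributions]\label{def:summ}
The distribution of a random subgraph $X$ of $K$ is \emph{summarized} if, for every $n$, the restriction of $X$ to $K_n$ is uniformly distributed given its degrees.
\end{definition}

For example, the distribution $P_\alpha$ that includes the edges of $K$ independently with probabilities \eqref{eq:beta} is summarized.

\subsection{Background on random graphs with given degrees}

\subsubsection{Edge probabilities}

The work closest to Theorem~\ref{thm:main} concerns \emph{tame} sequences, for which all $z_e$ are bounded away from $0$ and $1$. In this regime, \citet{cds11} identified the graph limit, \citet{bh13} found the asymptotic number of graphs, and \citet{im18} computed subgraph probabilities. \citet{lm24} treated tame margins for a wide class of random matrices. This includes the case singled out by Barvinok, in which fixed margins are replicated many times. When many vertices have equal degrees, symmetry can also turn estimates for sums into estimates for entries, as in \citet{dlp20}.

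In another direction, switching arguments give edge probabilities when the largest degrees are small relative to the number of edges \citep{mckay81,go23}, and \citet{lw24} treat nearly regular sequences. Within their ranges, several of these results are much more precise than ours. Each of them, however, restricts the degree sequence as a whole.

\subsubsection{Counting}

For arbitrary margins, \citet{barvinok10} showed that $e^{H(Z)}$ approximates the number of binary matrices within a factor $n^{O(n)}$, where $n$ counts both rows and columns. The lower bound was sharpened by \citet{gurvits15} and \citet{blp23}, using the capacity method of \citet{gurvits08}. Their correction factors depend on the margins and dimensions, whereas ours will depend on variances.

\subsubsection{Infinite arrays}

Let $\Ical$ be the $\sigma$-algebra of events that are unaffected by changing finitely many edges with zero net change at every vertex. The general theory of sufficiency \citep{dynkin78,lauritzen88} gives two facts that we will use. A summarized distribution is an extreme point of the set of summarized distributions if and only if it is trivial on $\Ical$. Moreover, every summarized distribution is a unique mixture of extreme ones.

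\citet{lauritzen88} showed that Rasch models are extreme under a divergence condition on their parameters, and that some such condition is needed. He later obtained a representation theorem for summarized matrices whose rows and columns are also exchangeable \citep{lauritzen03,lauritzen08}. To our knowledge, the exact condition for extremality, and a representation without exchangeability, have remained open.

\subsection{Weighted swaps}\label{sec:swaps}

A binary sequence is \emph{weighted exchangeable}, with weights $w_1,w_2,\dots>0$, if for each $r$ the probability of the initial segment $(x_1,\dots,x_r)$, divided by $\prod_iw_i^{x_i}$, is a symmetric function. We will use the following result of \citet{lauritzen88}, in the form given by \citet[Theorem~7]{bcrt24}.

\begin{theorem}[Weighted de Finetti theorem]\label{thm:weighted}
If $\sum_i\min\{w_i,1/w_i\}=\infty$, then every such sequence is a mixture, over $\gamma\in[0,\infty]$, of independent sequences whose $i$th term has odds $\gamma w_i$.
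\end{theorem}

We also borrow the two devices with which \citet{bcrt24} extend this theorem to general spaces. The first is to extract an exchangeable subsequence from a nonexchangeable sequence. The second finds the conditional law of one coordinate: swap it with each of many partners, weight the partners so that their individual biases cancel, and divide by a total weight that no single swap can change appreciably. For us, a swap is a degree-preserving switch of two edges. The new point is that $Z$ supplies weights for which the cancellation is forced by the degree constraints themselves.

\section{Main results}

\subsection{Framework}

Three conditions will appear in our answers.

\paragraph{Large variances.}
The variance of the degree of $i$ under $P_Z$ is
\[
V_i=\sum_{j\ne i}z_{ij}(1-z_{ij}).
\]
Our condition on an edge $ij$ will be that $V_iV_j$ is large compared with $n$. For a tame sequence this product has order $n^2$.

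\paragraph{Divergence.}
We call the parameters $\alpha$ of an infinite model \emph{divergent} if
\begin{equation}\label{eq:div}
\sum_{v\in T}\min\{\alpha_v,1/\alpha_v\}=\infty\quad\text{for each side $T$ of $K$}.
\end{equation}

\paragraph{Separation.}
We call a subgraph of $K$ \emph{separating} if, for every ordered pair of distinct vertices $u,u'$ on the same side, infinitely many vertices are adjacent to $u$ but not to $u'$.

\begin{example}\label{ex:hubs}
The first condition does not require the degrees to be comparable. Suppose that $Z$ has the form \eqref{eq:beta}, and let $a,b\notin\{i,j\}$ be distinct vertices with $\alpha_a\le\alpha_j$ and $\alpha_b\le\alpha_i$. Then $z_{ia},z_{jb}\le z_{ij}$, and identity \eqref{eq:cross} below gives
\[
z_{ia}(1-z_{ia})\,z_{jb}(1-z_{jb})\ge z_{ij}(1-z_{ij})^3z_{ab}.
\]
Thus, if $z_{ij}$ stays away from $0$ and $1$, then $V_iV_j/n\to\infty$ as soon as these pairs $ab$ carry a superlinear expected number of edges.
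\end{example}

\subsection{Main theorems}

We begin with the answer to Q1. All proofs are in Section~\ref{sec:proofs} and the appendices.

\begin{theorem}[Finite de Finetti theorem]\label{thm:main}
For every degree sequence $d$ and every set $E$ of $k$ pairs of vertices,
\[
\dtv\Big(\mathrm{Law}\big((X_e)_{e\in E}\big),\ \bigotimes_{e\in E}\mathrm{Bernoulli}(z_e)\Big)\le Ck\max_{ij\in E}\sqrt{\frac{n}{V_iV_j}}.
\]
\end{theorem}

In particular, $|\PP\{X_{ij}=1\}-z_{ij}|\le C\sqrt{n/(V_iV_j)}$ for every pair $ij$. The proof relies on the following estimate for the number of graphs.

\begin{theorem}[Counting]\label{thm:count}
For every degree sequence $d$,
\[
c^n\le N(d)\,e^{-H(Z)}\prod_{i=1}^n\sqrt{1+V_i}\le C^n.
\]
\end{theorem}

\subsection{Special case: binary matrices}

View an $m_1\times m_2$ binary matrix as a bipartite graph, and join every two rows by an edge. The degrees of the rows then exceed those of the columns by $m_1(m_1-1)$ in total. This forces every $x\in\Pcal(d)$ to equal $1$ between rows and $0$ between columns. Theorem~\ref{thm:main} therefore includes Barvinok's setting.

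\begin{corollary}\label{cor:matrix}
Let $X$ be uniform among the $m_1\times m_2$ binary matrices with any feasible margins, and let $Z$ be the maximum entropy matrix. Put $V_i=\sum_jz_{ij}(1-z_{ij})$ and $W_j=\sum_iz_{ij}(1-z_{ij})$. Then the joint law of the entries in any set $E$ of $k$ cells is within total variation distance
\[
Ck\max_{(i,j)\in E}\sqrt{\frac{m_1+m_2}{V_iW_j}}
\]
of that of independent $\mathrm{Bernoulli}(z_{ij})$ variables.
\end{corollary}

No fixed lower bound on $V_iW_j/(m_1+m_2)$ is enough to make the error vanish. The reason is related to the bias of joint maximum likelihood in the Rasch model \citep{andersen73}.

\begin{proposition}\label{prop:sharp}
For every $L<\infty$ there is a sequence of margins, with $m_1+m_2\to\infty$, and a cell $(i,j)$, such that $V_iW_j\ge L(m_1+m_2)$ and $\PP\{X_{ij}=1\}-z_{ij}$ converges to a nonzero limit.
\end{proposition}

\subsection{Beyond the finite case}

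The next two results hold for both choices of $K$, so they cover the $\beta$-model and the Rasch model.

\begin{theorem}[Zero-one law]\label{thm:01}
The distribution $P_\alpha$ is trivial on $\Ical$, or equivalently is an extreme summarized distribution, if and only if $\alpha$ is divergent.
\end{theorem}

\begin{theorem}[Infinite de Finetti theorem]\label{thm:dF}
A distribution on subgraphs of $K$ is a mixture of distributions $P_\alpha$ with divergent $\alpha$ if and only if it is summarized and almost surely separating. The mixing measure on these distributions is unique.
\end{theorem}

Being summarized is not enough, even if all $\alpha$ are allowed. For example, a uniformly random $2\times2$ permutation matrix, padded with zeros, is summarized and extreme, but its entries are dependent.

\section{Discussion}

Theorem~\ref{thm:main} shows that regularity of the degree sequence is not needed for edges to follow the maximum entropy model. It is enough that their endpoints offer many weighted switches. The proof needs no probabilistic information about the neighborhoods of those endpoints, because the identity $\sum_a(X_{ia}-z_{ia})=0$ takes its place.

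Three limitations remain. First, the error in Theorem~\ref{thm:main} is additive, so the theorem does not replace relative estimates for very unlikely edges. Second, Proposition~\ref{prop:sharp} proves optimality only among conditions on $V_iV_j/n$. We suspect that $\min\{V_i,V_j\}\to\infty$ is already sufficient, but we have not proved this. Third, we identify all separating extreme distributions, but we do not classify the others.

\section{Proofs of main results}\label{sec:proofs}

\subsection{Important properties}

We collect here the tools used below. Their proofs are deferred to Appendix~\ref{app:lemmas}.

\subsubsection{The entropy maximizer}

Part (a) of the next result is the graph version of an observation of \citet{barvinok10}. It implies that $X$ has the law $P_Z$ conditioned on the degrees being $d$.

\begin{proposition}\label{prop:Z}
\textup{(a)} For all $x\in\Pcal(d)$, we have $\prod_ez_e^{x_e}(1-z_e)^{1-x_e}=e^{-H(Z)}$, with $0^0=1$.

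\textup{(b)} For all distinct vertices $i,j,a,b$,
\begin{equation}\label{eq:cross}
z_{ij}z_{ab}(1-z_{ia})(1-z_{jb})=(1-z_{ij})(1-z_{ab})z_{ia}z_{jb}.
\end{equation}
\end{proposition}

\subsubsection{Point probabilities}

\begin{lemma}\label{lem:order}
Give each edge of a graph on $[n]$ a weight in $[0,1]$, and let $s_v$ be the total weight at $v$. There is an ordering of the vertices such that
\[
\prod_v(1+s_v^+)\ge(2e)^{-n}\prod_v(1+s_v),
\]
where $s_v^+$ is the total weight of the edges from $v$ to later vertices.
\end{lemma}

\begin{lemma}\label{lem:upper}
Attach independent Bernoulli variables $\xi_e$ to the edges of a graph on $[n]$. Let $D_v$ be a sum with one term, either $\xi_e$ or $1-\xi_e$, for each edge $e$ at $v$. Then
\[
\max_x\PP\{D=x\}\le C^n\prod_v(1+\mathrm{Var}\,D_v)^{-1/2}.
\]
\end{lemma}

A real polynomial is \emph{stable} if it does not vanish when all of its variables lie in the open upper half-plane. Nonzero linear forms with nonnegative coefficients are stable, as are elementary symmetric polynomials and products of stable polynomials \citep{wagner11}.

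\begin{lemma}\label{lem:lower}
Let $D=(D_1,\dots,D_n)$ be a bounded random vector of nonnegative integers, with $\E D\in\mathbb{Z}^n$. If $\E\prod_vy_v^{D_v}$ is stable, then
\[
\PP\{D=\E D\}\ge(3e)^{-n}\prod_v(1+\mathrm{Var}\,D_v)^{-1/2}.
\]
\end{lemma}

\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection{Outline of proof}

We compare graphs that contain $ij$ with graphs that do not, using the switch $\{ij,ab\}\leftrightarrow\{ia,jb\}$. With suitable weights on the partners $(a,b)$, the total weights of the available switches in the two directions are nearly in the ratio $1-z_{ij}$ to $z_{ij}$, whatever the neighborhoods of $i$ and $j$ may be. The only random error comes from the edges $ab$. We control it using Theorem~\ref{thm:count}, which is proved independently in Section~\ref{sec:count}.

\subsubsection{A bound on exponential moments}

We claim that, for any fixed coefficients $\theta_e\in[-1,1]$,
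\begin{equation}\label{eq:mgf}
\E\exp\Big(\sum_e\theta_e(X_e-z_e)\Big)\le\exp\Big(Cn+\sum_e\theta_e^2z_e(1-z_e)\Big).
\end{equation}
Let $P^\theta$ be the product measure obtained by tilting $P_Z$ by $\exp(\sum_e\theta_ex_e)$, and let $\Omega$ be the set of graphs with degrees $d$. The left side of \eqref{eq:mgf} equals
\[
\frac{P^\theta(\Omega)}{P_Z(\Omega)}\cdot\int\exp\Big(\sum_e\theta_e(x_e-z_e)\Big)\,\mathsf{d}P_Z(x).
\]
Tilting multiplies the variance of each edge indicator by at least $\exp(-1)$. Hence Lemma~\ref{lem:upper} gives $P^\theta(\Omega)\le C^n\prod_v(1+V_v)^{-1/2}$. By Proposition~\ref{prop:Z}(a) and Theorem~\ref{thm:count}, we have $P_Z(\Omega)\ge c^n\prod_v(1+V_v)^{-1/2}$. The integral is at most $\exp(\sum_e\theta_e^2z_e(1-z_e))$, because $\exp(t)\le1+t+t^2$ for $|t|\le1$. This proves \eqref{eq:mgf}.

\subsubsection{Choosing the weights}

Let $\varepsilon=\max_{ij\in E}\sqrt{n/(V_iV_j)}$. We may assume that $k\varepsilon\le1/20$, since otherwise the theorem is trivial. Fix $ij\in E$ and write $z=z_{ij}$. As $V_i,V_j\le n/4$, we have
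\begin{equation}\label{eq:Vlarge}
V_i,V_j\ge4/\varepsilon^2\ge80k/\varepsilon.
\end{equation}
Let $U$ be the set of vertices that belong to no pair in $E$. It omits at most $2k$ vertices. For distinct $a,b\in U$, define
\[
t_{a,b}=(1-z)z_{ia}z_{jb}+z(1-z_{ia})(1-z_{jb})\in[0,1].
\]
By \eqref{eq:cross}, these weights factorize in two ways:
\begin{equation}\label{eq:factor}
t_{a,b}\,z_{ab}=(1-z)z_{ia}z_{jb},\qquad t_{a,b}\,(1-z_{ab})=z(1-z_{ia})(1-z_{jb}).
\end{equation}
Next, set
\[
A=\sum_{a\in U}z_{ia}(1-X_{ia}),\qquad A'=\sum_{a\in U}(1-z_{ia})X_{ia},
\]
and define $B,B'$ in the same way with $j$ in place of $i$. Since $X$ and $Z$ have the same degree at $i$,
\[
|A-A'|=\Big|\sum_{a\in U}(z_{ia}-X_{ia})\Big|\le2k.
\]
Also, $A+A'=\sum_{a\in U}|X_{ia}-z_{ia}|\ge\sum_{a\in U}z_{ia}(1-z_{ia})\ge V_i-k/2$. Together with \eqref{eq:Vlarge}, these bounds show that, surely,
\begin{equation}\label{eq:balance}
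A\ge V_i/4,\qquad 1/A\le\varepsilon,\qquad|A'/A-1|\le\varepsilon.
\end{equation}
The same holds for $B,B'$ and $V_j$. In particular, $G=AB$ satisfies $G\ge n/(16\varepsilon^2)$.

\subsubsection{The total weight of the available switches}

With sums running over ordered pairs of distinct $a,b\in U$, let
\[
S_1=\sum_{a,b}t_{a,b}(1-X_{ia})(1-X_{jb})X_{ab},\qquad S_0=\sum_{a,b}t_{a,b}X_{ia}X_{jb}(1-X_{ab}).
\]
Writing $X_{ab}=z_{ab}+(X_{ab}-z_{ab})$ and using \eqref{eq:factor}, we obtain
\begin{equation}\label{eq:S}
S_1=(1-z)(AB-\Delta_1)+Y_1,\qquad S_0=z(A'B'-\Delta_0)-Y_0.
\end{equation}
Here $\Delta_1\in[0,A]$ and $\Delta_0\in[0,A']$ account for the missing terms with $a=b$, and
\[
Y_1=\sum_{a,b}t_{a,b}(1-X_{ia})(1-X_{jb})(X_{ab}-z_{ab}),\qquad Y_0=\sum_{a,b}t_{a,b}X_{ia}X_{jb}(X_{ab}-z_{ab}).
\]

Fix $\ell\in\{0,1\}$. Grouping $(a,b)$ with $(b,a)$, we can write $Y_\ell=\sum_e\tau_e(X_e-z_e)$ with $\tau_e\in[0,2]$. By \eqref{eq:factor}, we have $\sum_e\tau_ez_e\le AB$ if $\ell=1$, and $\sum_e\tau_e(1-z_e)\le A'B'\le2G$ if $\ell=0$. In both cases $\sum_e\tau_e^2z_e(1-z_e)\le4G$. Put $\lambda=n/(2\varepsilon G)\le8\varepsilon$. Then
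\[
\lambda\tau_e\le1,\qquad\sum_e(\lambda\tau_e)^2z_e(1-z_e)\le\frac{n^2}{\varepsilon^2G}\le16n.
\]
The coefficients $\lambda\tau_e$ are random, but they are functions of $(X_{ia},X_{ja})_{a\in U}$, which takes at most $4^n$ values. Summing \eqref{eq:mgf} over the possible coefficient vectors and both signs gives $\E\exp(\lambda|Y_\ell|)\le\exp(Cn)$. By Jensen's inequality, $\E[\lambda|Y_\ell|]\le Cn$, that is, $\E[|Y_\ell|/G]\le C\varepsilon$. Combining this with \eqref{eq:balance} and \eqref{eq:S} yields
\begin{equation}\label{eq:Sclose}
\E\big|S_1/G-(1-z)\big|+\E\big|S_0/G-z\big|\le C\varepsilon.
\end{equation}

\subsubsection{Averaging the switches}

The normalizer $G$ changes slightly under a switch, so we replace it by
\[
G_{a,b}=\big(1+A-z_{ia}(1-X_{ia})\big)\big(1+B-z_{jb}(1-X_{jb})\big).
\]
This does not depend on $X_{ij},X_{ab},X_{ia},X_{jb}$, and it satisfies $G\le G_{a,b}\le(1+\varepsilon)^2G$. Let $R_\ell$ be the sum $S_\ell$ with each term divided by $G_{a,b}$. Then $(1-2\varepsilon)S_\ell/G\le R_\ell\le S_\ell/G$, so \eqref{eq:Sclose} also holds with $R_\ell$ in place of $S_\ell/G$.

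Let $F$ be any function of $(X_e)_{e\in E\setminus\{ij\}}$ with $|F|\le1$. For fixed $(a,b)$, the switch is a bijection from the graphs in $\Omega$ that contain $ij,ab$ and omit $ia,jb$ to those that do the opposite. It preserves $F$ and $G_{a,b}$. Since $X$ is uniform on $\Omega$, summing over $(a,b)$ gives the exact identity
\[
\E[FX_{ij}R_1]=\E[F(1-X_{ij})R_0].
\]
As $X_{ij}-z=X_{ij}(1-z)-(1-X_{ij})z$, it follows that
\[
\big|\E[F(X_{ij}-z)]\big|\le\E|R_1-(1-z)|+\E|R_0-z|\le C\varepsilon.
\]
Finally, list $E$ as $e_1,\dots,e_k$. Taking $ij=e_r$ and choosing $F$ to be the appropriate sign, we get
\[
\E\big|\PP\{X_{e_r}=1\mid X_{e_1},\dots,X_{e_{r-1}}\}-z_{e_r}\big|\le C\varepsilon.
\]
Coupling the $k$ coordinates one at a time with independent Bernoulli variables proves the theorem.

\subsection{Proof of Theorem \ref{thm:count}}\label{sec:count}

By Proposition~\ref{prop:Z}(a), $N(d)e^{-H(Z)}$ is the probability under $P_Z$ that the degrees equal $d$. The upper bound is therefore a case of Lemma~\ref{lem:upper}. For the lower bound we pass through directed graphs, to which Lemma~\ref{lem:lower} applies.

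\subsubsection{Counting directed graphs}

Let $\vec N(d)$ be the number of loopless directed graphs in which each vertex $v$ has indegree and outdegree $d_v$, with opposite arcs allowed. Include each arc $(u,v)$ independently with probability $z_{uv}$. Each of these directed graphs then has probability $e^{-2H(Z)}$, by Proposition~\ref{prop:Z}(a) with $x_{uv}$ equal to half the number of arcs between $u$ and $v$. The outdegrees and the numbers of absent incoming arcs have the stable generating polynomial
\[
\prod_{(u,v):\,u\ne v}\big(z_{uv}y_u+(1-z_{uv})y'_v\big).
\]
Their means are integers, and both variables attached to $v$ have variance $V_v$. Thus Lemma~\ref{lem:lower} gives $\vec N(d)e^{-2H(Z)}\ge c^n\prod_v(1+V_v)^{-1}$. It remains to prove that
\begin{equation}\label{eq:compare}
N(d)^2\ge c^n\vec N(d).
\end{equation}

\subsubsection{From directed graphs to pairs of graphs}

Let $\Mcal$ be the set of vectors $(M_e)$ with entries in $\{0,1,2\}$ and degrees $2d$. For $M\in\Mcal$, the graph $\Gamma_M=\{e:M_e=1\}$ has even degrees. For a graph $\Gamma$ with degrees $2k_v$, let $\eo(\Gamma)$ count its \emph{Eulerian orientations}, those with outdegree $k_v$ at each $v$. Let $\bc(\Gamma)$ count its \emph{balanced colorings}, those with $k_v$ red and $k_v$ blue edges at each $v$. Forgetting directions in a directed graph, or adding two graphs, gives
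\[
\vec N(d)=\sum_{M\in\Mcal}\eo(\Gamma_M),\qquad N(d)^2=\sum_{M\in\Mcal}\bc(\Gamma_M).
\]
Let $\phi(\Gamma)=2^{|\Gamma|}\prod_v(1+k_v/2)^{-1/2}$, where $|\Gamma|$ is the number of edges. This depends only on the degrees of $\Gamma$. Lemmas~\ref{lem:upper} and~\ref{lem:lower}, applied to the outdegrees of a uniformly random orientation, show that
\begin{equation}\label{eq:eo}
c^n\phi(\Gamma)\le\eo(\Gamma)\le C^n\phi(\Gamma).
\end{equation}
(The lower bound also follows from \citet{schrijver83}.) We need one more lemma, proved in Appendix~\ref{app:color}.

\begin{lemma}\label{lem:color}
Suppose that a graph $\Gamma$ on $[n]$ has even degrees, and that each of its components has an even number of edges. Then $\bc(\Gamma)\ge c^n\eo(\Gamma)$.
\end{lemma}

\subsubsection{Merging the odd components}

Call a component \emph{odd} if it has an odd number of edges, and let $\Mcal_0$ consist of those $M\in\Mcal$ for which $\Gamma_M$ has no odd component. We define a map from $\Mcal$ to $\Mcal_0$ by joining odd components, in the spirit of \citet{fhm65}.

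Since $\sum_eM_e=\sum_vd_v$ is even, so is $|\Gamma_M|$. The odd components can therefore be paired, by any fixed rule. For each pair, take Euler tours $(u_s)$ and $(v_s)$ of the two components, extended periodically. The sequence $M_{u_sv_s}$ takes values in $\{0,2\}$ and has an odd period, so two consecutive terms are equal. This gives edges $uu'$ and $vv'$, one in each component, with $M_{uv}=M_{u'v'}=\mu\in\{0,2\}$. Reset
\[
M_{uv}=M_{u'v'}=1,\qquad M_{uu'}=M_{vv'}=\mu.
\]
This preserves the degrees of both $M$ and $\Gamma_M$. A connected graph with even degrees stays connected when one edge is removed, so the two components merge into one, with an even number of edges.

Doing this for every pair defines a map to $\Mcal_0$ that preserves $\phi(\Gamma_M)$. To invert it, it suffices to say of each component of the image either that it was untouched, or which four of its vertices were used. A component with $r$ vertices allows at most $1+r^4\le C^r$ answers, so the map is at most $C^n$-to-one. By Lemma~\ref{lem:color} and \eqref{eq:eo},
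\[
\vec N(d)\le C^n\sum_{M\in\Mcal}\phi(\Gamma_M)\le C^n\sum_{M\in\Mcal_0}\phi(\Gamma_M)\le C^n\sum_{M\in\Mcal_0}\bc(\Gamma_M)\le C^nN(d)^2.
\]
This proves \eqref{eq:compare}.

\subsection{Proofs of Theorems \ref{thm:01} and \ref{thm:dF}}

The main step is the following claim:
\begin{equation}\label{eq:claim}
\begin{gathered}
\text{if $Q$ is extreme summarized and almost surely separating,}\\
\text{then $Q=P_\alpha$ for some divergent $\alpha$.}
\end{gathered}
\end{equation}
Fix such a $Q$, and let $X\sim Q$.

\subsubsection{Extracting an exchangeable subsequence}

Take distinct vertices $u,u'$ on the same side, and let $v$ range over their common neighbors in $K$. As in the pairwise comparisons of \citet{rasch60}, we keep only the vertices $v_1<v_2<\cdots$ with $X_{uv}+X_{u'v}=1$. By separation there are infinitely many. Let $\mathcal{G}$ be generated by the sums $X_{uv}+X_{u'v}$, together with all edge indicators that occur in none of these sums.

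Interchanging two unequal terms of the sequence $(X_{uv_r})_{r\ge1}$, with $\mathcal{G}$ held fixed, is a degree-preserving switch. Since $Q$ is summarized, the sequence is exchangeable given $\mathcal{G}$. Its limiting frequency $\pi_{uu'}$ is unaffected by finitely many changes to $X$, so it is constant by extremality. By de Finetti's theorem, the sequence is i.i.d.\ $\mathrm{Bernoulli}(\pi_{uu'})$ and independent of $\mathcal{G}$. Separation gives $0<\pi_{uu'}<1$. Writing $\rho_{uu'}=\pi_{uu'}/(1-\pi_{uu'})$, we conclude that
\begin{equation}\label{eq:rho}
Q(X_{uv}=1,\,X_{u'v}=0,\,J)=\rho_{uu'}\,Q(X_{uv}=0,\,X_{u'v}=1,\,J)
\end{equation}
for every $v$ and every event $J$ determined by the remaining edges.

Given a third vertex $u''$ on the same side, choose $v\notin\{u,u',u''\}$ for which $(X_{uv},X_{u'v},X_{u''v})$ equals some nonconstant pattern with positive probability. Applying \eqref{eq:rho} to the three rearrangements of this pattern gives $\rho_{uu'}\rho_{u'u''}=\rho_{uu''}$. Also $\rho_{u'u}=1/\rho_{uu'}$. Hence $\rho_{uu'}=\alpha_u/\alpha_{u'}$ for some positive numbers $\alpha_u$.

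\subsubsection{Identifying $Q$}

We first check that $\alpha$ is divergent. Suppose that the sum in \eqref{eq:div} is finite for a side $T$, and let $u$ be a vertex whose neighbors in $K$ lie in $T$. For distinct neighbors $v,v_0$ of $u$, equation \eqref{eq:rho} gives
\[
Q(X_{uv}=1,\,X_{uv_0}=0)\le\alpha_v/\alpha_{v_0},\qquad Q(X_{uv}=0,\,X_{uv_0}=1)\le\alpha_{v_0}/\alpha_v.
\]
By separation, $X_{uv_0}$ almost surely takes both values as $v_0$ varies. The Borel--Cantelli lemma then shows that $X_{uv}=\mathbf{1}\{\alpha_v>1\}$ for all but finitely many $v$. Applied to two such vertices $u$, this contradicts separation.

Now put $w_{uv}=\alpha_u\alpha_v$. By \eqref{eq:rho}, the probability that $X$ equals $x$ on $K_n$, divided by $\prod_ew_e^{x_e}$, is unchanged when we exchange the values on two edges with a common endpoint. Such exchanges generate all permutations of the edges of $K_n$. So the edge indicators, listed with each $K_n$ as an initial segment, are weighted exchangeable with weights $w_e$. The edges at a single vertex already give $\sum_e\min\{w_e,1/w_e\}=\infty$.

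By Theorem~\ref{thm:weighted}, $Q$ is a mixture of product measures with odds $\gamma w_e$. These are all summarized, so extremality leaves a single value of $\gamma$, and separation excludes $0$ and $\infty$. Replacing $\alpha$ by $\sqrt{\gamma}\,\alpha$ proves \eqref{eq:claim}.

\subsubsection{Completing the proofs}

For fixed $u,u'$, the events $\{X_{uv}=1,X_{u'v}=0\}$ are independent under $P_\alpha$, and their probabilities are at least a positive multiple of $\min\{\alpha_v,1/\alpha_v\}$. So $P_\alpha$ is almost surely separating when $\alpha$ is divergent, and the same holds for mixtures of such distributions. Conversely, if a summarized distribution is almost surely separating, then so is almost every extreme component, and \eqref{eq:claim} applies. This proves Theorem~\ref{thm:dF}, except for uniqueness, which will follow from Theorem~\ref{thm:01}.

Let $\alpha$ be divergent. Almost every extreme component of $P_\alpha$ is some $P_{\alpha'}$ with divergent $\alpha'$. By the law of large numbers, the frequency $\pi_{uu'}$ equals $\alpha_u/(\alpha_u+\alpha_{u'})$ under $P_\alpha$, and the analogous expression under $P_{\alpha'}$. Thus almost every component has odds $\gamma\alpha_u\alpha_v$, for a random $\gamma\in(0,\infty)$. Two distinct edge indicators are uncorrelated under $P_\alpha$. Their covariance is also the covariance of two bounded, strictly increasing functions of $\gamma$. Hence $\gamma$ is constant, and $P_\alpha$ is extreme.

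Finally, suppose that the sum in \eqref{eq:div} is finite for a side $T$, and let $u$ have its neighbors in $T$. Under $P_\alpha$, the series $\sum_v(X_{uv}-\mathbf{1}\{\alpha_v>1\})$ almost surely has finitely many nonzero terms. Its value is $\Ical$-measurable. It is not constant, since its terms are independent and nondegenerate. This proves Theorem~\ref{thm:01}.

\appendix

\section{Proofs of supporting results}\label{app:lemmas}

\subsection{Proof of Proposition \ref{prop:Z}}

Let $x\in\Pcal(d)$. The function $h$ has infinite inward slope at $0$ and $1$. So if $z_e\in\{0,1\}$ and $x_e\ne z_e$ for some $e$, then a small step from $Z$ toward $x$ increases $H$, which is impossible. Thus $x-Z$ is supported on the coordinates with $0<z_e<1$, and small steps along $\pm(x-Z)$ stay in $\Pcal(d)$. Differentiating gives
\[
\sum_{e:\,0<z_e<1}(x_e-z_e)\log\frac{z_e}{1-z_e}=0,
\]
which proves (a). If the left side of \eqref{eq:cross} is positive, then slightly lowering $z_{ij},z_{ab}$ and raising $z_{ia},z_{jb}$ by the same amount gives a point $x\in\Pcal(d)$. For this $x$, the last display is \eqref{eq:cross}. The case where the right side is positive is symmetric, and otherwise both sides vanish.

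\subsection{Proof of Lemma \ref{lem:order}}

Order the vertices by independent uniform labels in $[0,1]$. Fix $v$, and condition on its label being $1-p$. Then $s_v^+=\sum_{e\ni v}\omega_e\xi_e$, where the $\omega_e$ are the weights and the $\xi_e$ are independent $\mathrm{Bernoulli}(p)$ variables. Since $\omega_e\le1$,
\[
\E\frac{s_v^+}{1+s_v^+}=\sum_{e\ni v}p\,\omega_e\,\E\frac{1}{1+\omega_e+(s_v^+-\omega_e\xi_e)}\ge\frac{ps_v}{2}\,\E\frac1{1+s_v^+}.
\]
Hence $\E[1/(1+s_v^+)]\le1/(1+ps_v/2)\le2/(p(1+s_v))$. By Jensen's inequality and integration over $p$, the unconditional mean of $\log\frac{1+s_v}{1+s_v^+}$ is at most $\int_0^1\log(2/p)\,\mathsf{d}p=\log(2e)$. Summing over $v$ shows that a suitable ordering exists.

\subsection{Proof of Lemma \ref{lem:upper}}

A sum of independent Bernoulli variables with total variance $s$ has characteristic function bounded in modulus by $\exp(-s(1-\cos t))$. By Fourier inversion, it takes each value with probability at most $C/\sqrt{1+s}$. Apply Lemma~\ref{lem:order} with the weights $\mathrm{Var}\,\xi_e$. Visit the vertices in order, and at $v$ reveal the edges to later vertices. This determines $D_v$, and given the past, $D_v=x_v$ has probability at most $C/\sqrt{1+s_v^+}$. Multiplying these bounds proves the lemma.

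\subsection{Proof of Lemma \ref{lem:lower}}

We follow the induction of \citet{gurvits08}, after damping the coefficients by Gaussian factors. Each of the following operations takes a stable polynomial to one that is stable or zero \citep{bb09,wagner11}:
\begin{itemize}
\item differentiating in one variable, or setting it to a real value, and hence extracting the coefficient of a power of that variable;
\item multiplying the coefficient of $y_v^k$ by $\exp(-(k-m)^2/\sigma^2)$ for every $k\ge0$, where $m\in\mathbb{R}$ and $\sigma>0$. Up to positive rescalings, this is Laguerre's multiplier sequence $q^{k^2}$ with $0<q<1$.
\end{itemize}
A stable polynomial in one variable has only real roots. If its coefficients are nonnegative, then they are log-concave with no internal zeros.

Write $m_v=\E D_v$ and $\sigma_v^2=1+\mathrm{Var}\,D_v$. For $0\le r\le n$ and positive $y_{r+1},\dots,y_n$, define
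\[
f_r=\E\Big[\prod_{v\le r}\mathbf{1}\{D_v=m_v\}\prod_{v>r}y_v^{D_v-m_v}\exp\big(-(D_v-m_v)^2/\sigma_v^2\big)\Big],\qquad\kappa_r=\inf f_r.
\]
Jensen's inequality gives $\kappa_0\ge e^{-n}$, and $\kappa_n=\PP\{D=\E D\}$.

Fix $r\ge1$ and $y_{r+1},\dots,y_n$. We can write
\[
f_{r-1}=\sum_ka_k\,y_r^{k-m_r}\exp\big(-(k-m_r)^2/\sigma_r^2\big),\qquad\text{where }a_{m_r}=f_r.
\]
By the facts above, $(a_k)$ is log-concave with no internal zeros. If $a_{m_r}>0$, then some $y_r>0$ satisfies $a_ky_r^{k-m_r}\le a_{m_r}$ for all $k$. Therefore
\[
\kappa_{r-1}\le f_r\sum_{k\in\mathbb{Z}}\exp(-k^2/\sigma_r^2)\le(1+\sqrt{\pi}\,\sigma_r)f_r\le3\sigma_rf_r.
\]
If $a_{m_r}=0$, then all nonzero $a_k$ lie on one side of $m_r$, and the same inequality follows by sending $y_r$ to $0$ or $\infty$. Taking the infimum gives $\kappa_{r-1}\le3\sigma_r\kappa_r$, and iterating proves the lemma.

\subsection{Proof of Lemma \ref{lem:color}}\label{app:color}

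Both counts are products over components. We may thus assume that $\Gamma$ is connected, with $n\ge3$ vertices and degrees $2k_v>0$.

We first show that the number $\tau$ of spanning trees is at least $c^n\prod_vk_v$, a weak form of a bound of \citet{kostochka95}. Order the vertices by Lemma~\ref{lem:order} with unit weights, and let each vertex that has a later neighbor choose an edge to one of them. Different choices give different forests, and there are $\prod_v\max\{1,s_v^+\}\ge c^n\prod_vk_v$ of them. Each forest lies in a spanning tree, and each spanning tree contains at most $2^n$ forests. The bound follows.

Next, fix a directed edge, and count the Euler tours of $\Gamma$ that begin with it. Exactly half of the Eulerian orientations contain this directed edge. By the BEST and matrix-tree theorems \citep[Section~5.6]{stanley99}, each of them carries $\det(L)\prod_v(k_v-1)!$ such tours, where $L$ is its directed Laplacian with one vertex deleted. Write $L=L_s+L_a$, with $L_s$ symmetric and $L_a$ skew-symmetric. Then $L_s$ is half the reduced Laplacian of $\Gamma$, so it is positive definite. Since $L_s^{-1/2}L_aL_s^{-1/2}$ is real and skew-symmetric,
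\[
\det L\ge\det L_s=2^{1-n}\tau.
\]
Hence there are at least $c^n\eo(\Gamma)\prod_vk_v!$ tours.

Color the edges of a tour alternately, starting with red. As $|\Gamma|$ is even, this gives a balanced coloring, and at each vertex the tour matches the red edges to the blue edges. The coloring and these matchings determine the tour. So there are at most $\bc(\Gamma)\prod_vk_v!$ tours, which proves the lemma.

\section{Proof of Proposition \ref{prop:sharp}}

Fix an integer $s\ge1$, put $m=3s-1$, and let $k\to\infty$ through multiples of $10m$. Take $k$ columns with sum $s$ and $k$ columns with sum $2s$. Take one row, numbered $0$, with sum $13k/10$, and $m$ further rows that share the remaining total equally. Let $j$ be a column with sum $s$.

Suppose that row $0$ is given, with $a$ ones in the first group of columns and $b=13k/10-a$ in the second. Fill in the rest of each column independently and uniformly, subject to its sum. The other $m$ row sums then have the required means, and their generating polynomial is proportional to a product of elementary symmetric polynomials. By Lemma~\ref{lem:lower}, they all take the required value with probability $k^{-O(1)}$, where the implied constant depends on $s$. Since
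\[
\binom{m}{s-1}\Big/\binom{m}{s}=\frac12,\qquad\binom{m}{2s-1}\Big/\binom{m}{2s}=2,
\]
the law of $a$ under the uniform distribution is proportional to $\binom{k}{a}\binom{k}{b}2^{b-a}$, up to polynomial factors. So $(a/k,b/k)$ converges in probability to the maximizer of $h(x)+h(y)+(y-x)\log2$ on the line $x+y=13/10$, which is $(1/2,4/5)$. By symmetry, $\PP\{X_{0j}=1\}\to1/2$.

Also by symmetry, $Z$ has entries $x$ and $y$ in row $0$, where $x+y=13/10$, and entries $(s-x)/m$ and $(2s-y)/m$ in the other rows. The pair $(x,y)$ does not depend on $k$, and \eqref{eq:cross} reads
\[
x(1-y)(2s-y)(2s-1+x)=y(1-x)(s-1+y)(s-x).
\]
At $(1/2,4/5)$ the two sides differ by $s/50$. Hence $z_{0j}=x\ne1/2$.

Finally, as $s\to\infty$, this equation tends to $4x(1-y)=y(1-x)$, so $x\to1/2$. For all large $s$ we therefore have $V_0\ge k/5$ and $W_j\ge s/2$. The matrix has $2k+3s\le3k$ rows and columns in total, so $V_0W_j/(m_1+m_2)\ge s/30$. Choosing $s$ large enough completes the proof.

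\end{document}
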